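\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ls{\lesssim}
\def\la{\lessapprox}
\def\rd{\partial}
\def\ep{\epsilon}
\def\ub{\underline{u}}
\def\wh{\hat{w}}
\def\R{\mathbb R}
\def\bg{\mathbf g}
\def\K{\mathcal K}
\def\W{\mathcal W}
\def\X{\mathcal X}
\def\m{\mathfrak m}

\title[Morawetz estimates and momentum bounds]{Morawetz estimates and momentum bounds for the Einstein-Vlasov system. Global existence in polarized cylindrical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the $(3+1)$-dimensional Einstein-Vlasov system in polarized cylindrical symmetry, with the axis included. We prove that every smooth areal initial data set has a maximal development which is smooth for all areal time. The data may be arbitrarily large and the particles may cross the axis. Fj\"allborg \cite{F} showed that a first singularity can only form at the axis; we show that it does not form. The proof carries over to gravity the scheme of Luk-Strain \cite{LS} for the Vlasov-Maxwell system, in which the field is integrated along characteristics and a sublinear inequality is derived between the field and the momenta. The main new estimate bounds the integral of the connection along every causal curve.
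\end{abstract}

\maketitle

\section{Introduction}

The Einstein-Vlasov system describes a self-gravitating collisionless gas. Its unknowns are a Lorentzian metric $\bg$ on a $4$-manifold and a function $f\geq 0$ on the future unit mass shell of the cotangent bundle. The function $f$ is constant along the geodesic flow, and
\begin{equation}\label{EV}
\mathrm{Ric}(\bg)-\tfrac12 R(\bg)\,\bg=\mathbf T,\qquad \mathbf T_{\alpha\beta}=\int p_\alpha p_\beta\, f\, d\mathrm{vol}(p).
\end{equation}
We work in \emph{polarized cylindrical symmetry}. This means that $(\bg,f)$ is invariant under translations in $z$, rotations in $\theta$, and each of the reflections $z\mapsto -z$ and $\theta\mapsto-\theta$. In \emph{areal coordinates},
\begin{equation}\label{metric}
\bg=e^{-2\psi}g+e^{2\psi}dz^2,\qquad g=-e^{2a}dt^2+e^{2b}dr^2+r^2d\theta^2,
\end{equation}
where $a,b,\psi$ depend on $(t,r)$ and $a=b=0$ on the axis $r=0$. Smoothness always refers to the Cartesian coordinates $x=(r\cos\theta,r\sin\theta)$.

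The momenta $L=p_\theta$ and $k=p_z$ are conserved. We set $w=e^{-b}p_r$ and
$$
M^2=e^{-2\psi}+k^2e^{-4\psi},\qquad \mu^2=M^2+\frac{L^2}{r^2},\qquad E=\sqrt{\mu^2+w^2},\qquad \wh=\frac wE.
$$
With $\langle h\rangle=\int hf\,(rE)^{-1}dw\,dL\,dk$, the matter quantities are
$$
\rho=\langle E^2\rangle,\quad j=\langle Ew\rangle,\quad P_r=\langle w^2\rangle,\quad P_\theta=\langle L^2/r^2\rangle,\quad S=\langle \tfrac12e^{-2\psi}+k^2e^{-4\psi}\rangle.
$$
The usual reduction along $\rd_z$ turns \eqref{EV} into the $(2+1)$-dimensional system
\begin{equation}\label{reduced}
\mathrm{Ric}(g)-\tfrac12R(g)\,g=\mathsf T:=2\,d\psi\otimes d\psi-|d\psi|_g^2\,g+\langle p\otimes p\rangle,\qquad \Box_g\psi=-S.
\end{equation}
Write $c=e^{a-b}$, $\Pi=c^{-1}\psi_t$, $\Psi=\psi_r$ and $U=(\Pi,\nabla_x\psi)$, so that $|U|^2=\Pi^2+\Psi^2$. Then \eqref{reduced} reads
\begin{gather}
b_r=r(|U|^2+e^{2b}\rho),\qquad a_r=r(|U|^2+e^{2b}P_r),\qquad b_t=cr(2\Pi\Psi-e^{2b}j),\label{constr}\\
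(ca_r)_r-(c^{-1}b_t)_t=c(\Pi^2-\Psi^2+e^{2b}P_\theta),\label{gauss}\\
\Pi_t=r^{-1}(rc\Psi)_r+e^{a+b}S,\qquad \Psi_t=(c\Pi)_r.\label{wave}
\end{gather}
The characteristics of the Vlasov equation satisfy
\begin{equation}\label{char}
\dot r=c\wh,\qquad \dot w=\frac{cL^2}{r^3E}-\mathcal G,\qquad \mathcal G=b_tw+ca_rE+\frac{cMM_r}{E}.
\end{equation}
Equivalently, they project to geodesics of $\mu^2(-e^{2a}dt^2+e^{2b}dr^2)$, and the rapidity $\chi$, defined by $\wh=\tanh\chi$, obeys
\begin{equation}\label{rapidity}
\dot\chi=-(ca_r+\wh b_t)-(c\,\rd_r+\wh\,\rd_t)\log\mu .
\end{equation}

\subsection{Notation}
An \emph{areal data set} is a smooth symmetric quadruple $(f_0,\psi_0,\Pi_0,b_0)$ on $\R^2_x$ which satisfies the first equation in \eqref{constr}, with $b_0(0)=0$ and $f_0\geq0$. We require that the part of the support of $f_0$ lying over any compact set of $x$ be compact. The last equation in \eqref{constr} then determines the remaining component of the second fundamental form, and all the constraints hold. The data set is \emph{localized} if $f_0$, $\psi_0$ and $\Pi_0$ are supported in some disc $r\leq R_0$. In that case $b_0$ equals a constant $b_\infty$ for $r\geq R_0$.

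A \emph{causal curve} is a $C^1$ curve $r=\gamma(t)>0$ with $\dot\gamma=c\nu$ and $|\nu|\leq1$. It is an \emph{ingoing} or \emph{outgoing ray} if $\nu=-1$ or $\nu=1$. A \emph{particle} is a characteristic in the support of $f$ with $L\neq0$. Particles do not meet the axis. They are dense in the support and have full measure for $d\m=f\,dx\,dp_1dp_2\,dk$.

In Sections \ref{sec.cons}--\ref{sec.GS} we deal with a solution with localized data on an interval $[0,T_*)$, where $T_*<\infty$. The constants in $A\ls B$ and $A=O(B)$ may depend on $T_*$ and on the restriction of the solution to $[0,T_*/2]$. They are uniform as $t\uparrow T_*$ and do not depend on the curve or particle considered.

\subsection{Main results}
Whether collisionless matter forms naked singularities is an old question. Infinite cylinders of dust do so, and this was one motivation for the hoop conjecture of Thorne \cite{T72}. Shapiro-Teukolsky \cite{ST} found numerical evidence of singular spindles in the collapse of prolate clouds. On the other hand, Apostolatos-Thorne \cite{AT} showed that any amount of counter-rotation halts the collapse of a thin cylindrical shell. This suggests that a smooth distribution function should prevent cylindrical singularities altogether.

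For large solutions of \eqref{EV}, the known theory stops at the fixed points of the symmetry group. Global foliations exist for Gowdy and $T^2$ symmetry \cite{A99,ARW}, where there is no axis. In spherical symmetry a first singularity must form at the center \cite{RRS,DR}, and there are global solutions for small data \cite{RR} and for outgoing matter \cite{AKR}. Without symmetry, Minkowski space is stable \cite{FJS,LT}. See \cite{A11} for a survey. In cylindrical symmetry, the vacuum and electrovacuum problems were solved by Berger-Chru\'sciel-Moncrief \cite{BCM}. With Vlasov matter, the closest earlier result is the following one, which we state informally and do not use.

\begin{theorem}[Fj\"allborg \cite{F}]
If a cylindrically symmetric solution of the Einstein-Vlasov system develops a singularity, then the first singularity occurs at the axis.
\end{theorem}

To our knowledge, regularity at the axis has remained open. We prove it in the polarized class.

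\begin{theorem}\label{main}
Let $(f_0,\psi_0,\Pi_0,b_0)$ be any areal data set. Its maximal globally hyperbolic development is $\R_t\times\R^2_x\times\R_z$, with a smooth metric of the form \eqref{metric}. The function $f$ is smooth, and its momentum support is bounded over every compact set of $(t,x)$. If the data are localized, then $0\leq a\leq b\leq b_\infty$ everywhere.
\end{theorem}

\begin{remark}
There is no smallness or decay assumption. One prescribes $\psi_0$, $\Pi_0$ and $f_0(r,w,L,k)$ and solves the linear equation $(e^{-2b})_r=-2r|U|^2e^{-2b}-2r\rho$. The only requirement is that the solution stay positive, that is, that $\nabla r$ be spacelike on the initial slice. For localized data, the angle deficit $2\pi(1-e^{-b_\infty})$ can be any number in $[0,2\pi)$.
\end{remark}

\begin{remark}
Our bounds depend on the time interval. We do not prove geodesic completeness or decay, and we do not treat the second polarization of the gravitational field.
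\end{remark}

\subsection{Strategy of proof}

\subsubsection{The scheme of Luk-Strain}
For the relativistic Vlasov-Maxwell system, Luk-Strain \cite{LS} reduce continuation to a bound for the integral of the field along characteristics. They estimate the momenta by a space-time norm of the field. They then estimate that norm by the momenta, using the Glassey-Strauss decomposition \cite{GS} and Strichartz estimates. With the conservation laws and an a priori assumption on a low moment of $f$, the resulting inequality is sublinear. Integration of the field along characteristics was also used by Pallard \cite{P}. (Global existence for that system was recently announced in \cite{OAI}; we use nothing from that work.)

We follow the same plan with $X=2+\sup|U|$. We show that
$$
\sup E\ls_\ep X^\ep\qquad\mbox{and}\qquad X\ls_\ep X^\ep(\sup E)^C\qquad\mbox{for every }\ep>0,
$$
and no a priori assumption is needed. Strichartz estimates are not available at the outset, because the conservation laws give no continuity for the wave speed $c$. We replace them by an estimate of Morawetz type \cite{M}.

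\subsubsection{Integrals along characteristics}
By \eqref{rapidity}, the momenta are driven by the connection form
\begin{equation}\label{varpi}
\varpi=ca_r\,dt+c^{-1}b_t\,dr .
\end{equation}
Its coefficients are of the size of the energy density, so the problem is energy critical. By \eqref{gauss}, $d\varpi$ is the tangential pressure. The use of the space-time integral of this pressure to control geodesics goes back to Dafermos-Rendall \cite{DR}. The matter part of the pressure is non-negative, but the wave part $c(\Pi^2-\Psi^2)$ has no sign.

We observe that the wave part is non-negative modulo an exact form and integrable terms. To see this, we pass to the potential which is dual to $\psi$ in $2+1$ dimensions and use that $c$ decreases in $r$. As a result, $\int\varpi$ is bounded along every causal curve, whatever the size of the energy. After a bounded boost, the rapidity of a particle is then almost monotone, and this gives $\sup E\ls_\ep X^\ep$.

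\subsubsection{Regularity at the axis}
In suitable null coordinates, a multiple of $\psi$ solves the flat wave equation on $\R^{1+2}$. A Glassey-Strauss decomposition, in the form given by Bouchut-Golse-Pallard \cite{BGP}, bounds its gradient in $C^{1/3}$ by a power of the momenta. This does not bound the curvature. It does bound the \emph{integral} of the curvature along each characteristic, which suffices for the equation of geodesic deviation. The use of that equation to estimate $\nabla f$ is taken from Rein-Rendall \cite{RR}.

\subsection{Outline of the paper}
Section \ref{sec.cons} contains the conservation laws, and Section \ref{sec.local} contains local existence and a continuation criterion. The Morawetz estimates are proved in Section \ref{sec.mor} and applied to the momenta in Section \ref{sec.mom}. The field is estimated in Section \ref{sec.GS}. Theorem \ref{main} is proved in Section \ref{sec.proof}.

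\section{Conservation laws}\label{sec.cons}

The flow preserves $\|f\|_{L^\infty}$, the supremum of $|k|$ on the support, and the measure $d\m$. The next proposition expresses the conservation of Thorne's C-energy \cite{T65}.

\begin{proposition}\label{cons}
The functions $f$ and $\psi$ are supported in $r\leq R_0+t$. Moreover,
\begin{gather}
0\leq a\leq b\leq b_\infty,\qquad c_r=-rce^{2b}\langle\mu^2\rangle\leq0,\qquad \int_0^\infty(|U|^2+\rho)\,r\,dr\leq b_\infty,\label{energy}\\
\int|c_r|\,dt\leq2b_\infty\quad\mbox{along every ray}.\label{rayflux}
\end{gather}
\end{proposition}

\begin{proof}
Since $\rho-P_r=\langle\mu^2\rangle\geq0$, \eqref{constr} gives $0\leq a\leq b$ and the formula for $c_r$. Hence $c\leq1$, which gives the statement on the supports. Outside the supports $b_t=b_r=0$, so $b=b_\infty$ there. Integrating $b_r$ gives the rest of \eqref{energy}. Finally,
\begin{equation}\label{bray}
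(\rd_t\pm c\,\rd_r)b=\pm cr\big((\Pi\pm\Psi)^2+e^{2b}(\rho\mp j)\big),
\end{equation}
and $\langle\mu^2\rangle=\langle(E-w)(E+w)\rangle\leq2(\rho\mp j)$. This implies \eqref{rayflux}.
\end{proof}

In particular $e^{-b_\infty}\leq c\leq1$. We will use the averages
$$
q=\frac1r\int_0^r\Pi\,r'dr',\qquad \sigma=\frac1r\int_0^re^{a+b}S\,r'dr'.
$$
By \eqref{wave}, they satisfy
\begin{equation}\label{qeq}
q_r+\frac qr=\Pi,\qquad q_t=c\Psi+\sigma .
\end{equation}

\begin{proposition}\label{source}
We have $|\psi|\ls\sqrt{\log(2+1/r)}$, and the functions $q/r$, $S$ and $\sigma/r$ are bounded in $L^2(r\,dr)$, uniformly on $[0,T_*)$.
\end{proposition}

\begin{proof}
The first bound follows from \eqref{energy} and the Cauchy-Schwarz inequality. It implies $M^2\ls r^{-1/10}$ on the support of $f$. Splitting the momentum integral at $(w^2+L^2/r^2)^{1/2}=\Lambda$ gives $\langle1\rangle\ls\Lambda+\Lambda^{-2}\rho$, and so $\langle 1\rangle\ls\rho^{1/3}$. Thus $S\leq\langle M^2\rangle\ls r^{-1/10}\rho^{1/3}$, which is bounded in $L^2(r\,dr)$ by H\"older's inequality. The bounds for $q/r$ and $\sigma/r$ follow from Hardy's inequality.
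\end{proof}

\section{Local existence}\label{sec.local}

We use the following theorem of Choquet-Bruhat \cite{CB}, in the form given by Ringstr\"om \cite{Ri}. Smooth data for \eqref{EV} which satisfy the constraints, and have locally bounded momentum support, possess a maximal globally hyperbolic development. It is smooth, unique up to isometry, and every globally hyperbolic development embeds into it. Consequently it inherits the symmetries of the data.

\begin{theorem}\label{local}
Localized areal data have a unique smooth solution of the form \eqref{metric} on some interval $|t|<T_{loc}$. A solution on $[0,T_*)$ extends smoothly beyond $T_*$ provided that
\begin{equation}\label{crit}
\sup_{\mathrm{supp} f}E\ls1,\qquad |U|\ls1,\qquad |\Psi(t,r)|+|\Pi(t,r)-\Pi(t,0)|\ls r^{1/3}.
\end{equation}
\end{theorem}

For the first assertion, we only have to construct areal coordinates on the development. The reflection in $z$ gives the splitting $\bg=e^{-2\psi}g+e^{2\psi}dz^2$. Put $r^2=g(\rd_\theta,\rd_\theta)$, and let $K$ be the vector field dual, with respect to $g$, to the $2$-form $\frac12d(\rd_\theta^\flat)$. This field is smooth and orthogonal to $\rd_\theta$ and $\nabla r$, so its orthogonal distribution is integrable. On the initial slice it is $e^{-b}$ times the unit normal. Label the leaves of $K^\perp$ by the proper time of $g$ on the axis, and transport $x$ along $K$. This gives \eqref{metric}. The construction works for a uniform time, because $g$ is a flat cone for large $r$.

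In the rest of this section we assume \eqref{crit}. Then $|\psi|\ls1$ and $M\sim E\sim1$, all moments of $f$ are bounded, and $|\wh|$ stays away from $1$. Also
\begin{equation}\label{small}
|a_r|+|b_r|+|b_t|+|\sigma|\ls r,\qquad |\mathcal G|+|\Pi-2q/r|\ls r^{1/3}.
\end{equation}
Let $v=(w^2+L^2/r^2)^{1/2}$ and $\mathfrak d=1+v\,r^{-2/3}$.

\begin{lemma}\label{virial}
Along every particle, $\int_0^{T_*}\mathfrak d\,dt\ls1$.
\end{lemma}

\begin{proof}
Let $N=(v^2+r^{4/3})^{1/2}$. By \eqref{char}, $\frac{d}{dt}v^2=-2w\mathcal G$, and so $|\dot N|\ls r^{1/3}$. Therefore
$$
\frac d{dt}\frac{r^{1/3}w}{N}=\frac{c\,r^{-2/3}}{NE}\Big(\frac{w^2}3+\frac{L^2}{r^2}\Big)+O\Big(\frac{r^{2/3}}N\Big).
$$
Since $r^{2/3}\leq N$, we get $\int r^{-2/3}v^2N^{-1}dt\ls1$. It remains to note that $r^{-2/3}v\leq r^{-2/3}N\leq r^{-2/3}v^2N^{-1}+1$.
\end{proof}

Let $n=e^{-a}\rd_t$, $e_r=e^{-b}\rd_r$ and $e_\theta=r^{-1}\rd_\theta$. Tensors are measured in this frame. A prime denotes $e^{-a}\frac d{dt}$ along a particle, acting on tensors through the connection $\nabla$ of $g$. By \eqref{small} and \eqref{char},
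\begin{equation}\label{frame}
|n'|+|b'|+|\psi'|+|E'|\ls1,\qquad |e_r'|+|e_\theta'|+|\wh'|\ls1+v/r .
\end{equation}

\begin{lemma}\label{hessian}
Let $\W$ be a symmetric contravariant $2$-tensor along a particle, with $|\W|+|\W'|\ls1$. Then for all $t_1<t_2<T_*$,
$$
\Big|\int_{t_1}^{t_2}\nabla^2\psi\cdot\W\;e^a\,dt\Big|\ls1 .
$$
\end{lemma}

\begin{proof}
Replacing $\W$ by $e^{-b}\W$, we may work with $h=e^b\nabla^2\psi$. We have $h_{n\theta}=h_{r\theta}=0$ and $h_{\theta\theta}=e^{-b}\Psi/r$. Up to $O(1)$,
$$
h_{nn}=n\Pi,\qquad h_{nr}=e_r\Pi=n\Psi,\qquad h_{rr}=e_r\Psi,\qquad h_{nn}=h_{rr}+h_{\theta\theta}.
$$
The last relation is the wave equation. Put $D=h_{rr}-h_{\theta\theta}$. Then
\begin{equation}\label{hW}
h\cdot\W=h_{\theta\theta}\,(3\W^{nn}+\mathrm{tr}_g\W)+D\,(\W^{nn}+\W^{rr})+2h_{nr}\W^{nr}+O(1).
\end{equation}
On functions of $(t,r)$, the prime acts as $n+\wh e_r$. We use \eqref{qeq}, \eqref{small} and $\wh h_{\theta\theta}=O(\mathfrak d)$ to find, up to $O(\mathfrak d)$,
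$$
(q/r)'=h_{\theta\theta},\qquad (\Pi-2q/r)'=D+\wh h_{nr},\qquad \Psi'=h_{nr}+\wh D .
$$

In the first term of \eqref{hW} we integrate by parts. This is harmless, because $q/r$ is bounded and the coefficient has a bounded derivative. For the other terms we solve the last two relations for $D$ and $h_{nr}$, which is possible since $1-\wh^2\gtrsim1$. We obtain multiples of $(\Pi-2q/r)'$ and $\Psi'$. By \eqref{frame}, their coefficients are bounded and have derivatives $O(1+v/r)$. Both $\Pi-2q/r$ and $\Psi$ are $O(r^{1/3})$, so an integration by parts leaves the integrand $O(\mathfrak d)$. Lemma \ref{virial} completes the proof.
\end{proof}

\begin{proposition}\label{jacobi}
The derivative of the characteristic flow in the variables $(x,p_1,p_2,k)$, between any two times in $[0,T_*)$, is uniformly bounded on the support of $f$. In particular $\|\nabla f\|_{L^\infty}\ls1$.
\end{proposition}

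\begin{proof}
By continuity it suffices to consider particles. Each is a geodesic of $\bg$, with proper time $d\lambda=e^{a-2\psi}E^{-1}dt$. The connection coefficients of $\bg$ in the frame $(n,\rd_{x^1},\rd_{x^2},\rd_z)$ are bounded, by \eqref{small} and \eqref{crit}. Hence a parallel orthonormal frame along the geodesic is boundedly equivalent to that frame. Let $\frac{d^2}{d\lambda^2}J=\mathcal RJ$ be the Jacobi equation in the parallel frame.

The curvature of $\bg$ is a linear combination of $\mathrm{Riem}(g)$, $d\psi\otimes d\psi$ and $\nabla^2\psi$, with coefficients built from $g$ and $e^\psi$. In three dimensions $\mathrm{Riem}(g)$ is determined algebraically by $\mathsf T$, so it is bounded. The connections of $\bg$ and $g$ differ by $O(|U|)$. Thus each entry of $\mathcal R$ has the form $\nabla^2\psi\cdot\W+O(1)$ with $|\W|+|\W'|\ls1$. By Lemma \ref{hessian} and \eqref{frame}, the primitive $Q=\int\mathcal R\,d\lambda$ is bounded. With $Y=\frac{d}{d\lambda}J-QJ$, the Jacobi equation becomes
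$$
\tfrac d{d\lambda}J=QJ+Y,\qquad \tfrac d{d\lambda}Y=-Q^2J-QY .
$$
Gronwall's inequality bounds $(J,\frac d{d\lambda}J)$ in both time directions.

The corresponding variation at fixed $t$ is obtained by subtracting from $J$ a bounded multiple of the tangent vector. The covariant variation of the momentum is $\frac d{d\lambda}J$. It differs from the variation of $(p_1,p_2,k)$ by bounded connection coefficients times $J$. This proves the claim.
\end{proof}

\begin{proposition}\label{higher}
For every $m\geq1$, the quantity $\X_m=1+\|f\|_{H^m}+\|U\|_{H^m}$ is bounded on $[0,T_*)$.
\end{proposition}

\begin{proof}
All norms are taken over a fixed ball which contains the supports. Let $\bar g$ be the spatial part of $g$, and let $\mathfrak g=(a,b,\bar g^{ij},\psi)$. Then $\mathfrak g$ is uniformly Lipschitz in $x$. The quantities $\mathsf T(n,n)$, $\mathsf T_{ij}$ and $S$ are sums of smooth functions of $(\mathfrak g,U)$ and of momentum integrals of $f$ against smooth functions of $(\mathfrak g,p,k)$. By the Moser estimates \cite[Chapter 13]{Ta}, their $H^m$ norms are $\ls\X_m+\|\mathfrak g\|_{H^m}$. In Cartesian form, \eqref{constr} gives
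$$
\rd_ib=e^{2b}\mathsf T(n,n)\,x^i,\qquad \rd_ia=\mathsf T_{ij}x^j,\qquad \bar g^{ij}=\delta^{ij}-x^iW^j,
$$
where $W=(1-e^{-2b})x/r^2$ satisfies $\mathrm{curl}\,W=0$ and $\mathrm{div}\,W=2\mathsf T(n,n)$. By induction on $m$,
\begin{equation}\label{gHm}
\|\mathfrak g\|_{H^{m+1}}\ls\X_m .
\end{equation}

The wave equation is the symmetric hyperbolic system $\Pi_t=\mathrm{div}(c\nabla_x\psi)+e^{a+b}S$, $\rd_t\nabla_x\psi=\nabla_x(c\Pi)$. Since $U$ and $\nabla_xc$ are bounded, the usual commutator estimate and \eqref{gHm} give
\begin{equation}\label{UHm}
\|U(t)\|_{H^m}\ls1+\int_0^t\X_m\,dt' .
\end{equation}

The Vlasov equation is $\rd_tf+\mathcal V\cdot\nabla f=0$, where $\mathcal V$ is the Hamiltonian vector field of $e^a(M^2+\bar g^{ij}p_ip_j)^{1/2}$. It is a smooth function of $(\mathfrak g,\nabla_x\mathfrak g,p,k)$. So $\mathcal V$ and all its momentum derivatives are $O(\X_m)$ in $H^m_x$. Differentiate the equation $m$ times. The terms containing $\nabla\mathcal V\,\nabla^mf$ form a linear system along each characteristic. Its propagator is a tensor power of the derivative of the backward flow, which is bounded by Proposition \ref{jacobi}. As the flow preserves volume,
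\begin{equation}\label{fHm}
\|\nabla^mf(t)\|_{L^2}\ls1+\int_0^t\sum_{i=2}^m\big\||\nabla^i\mathcal V|\,|\nabla^{m+1-i}f|\big\|_{L^2}\,dt' .
\end{equation}

We argue by induction on $m$. For $m=1$ the sum is empty. For $m\geq2$, the term $i=m$ is $O(\X_m)$ because $\nabla f$ is bounded. For $2\leq i\leq m-1$, we place the two factors in $L^4_xL^\infty_{p,k}$ and $L^4_xL^2_{p,k}$. By the two-dimensional inequality $\|\cdot\|_{L^4}^2\ls\|\cdot\|_{L^2}\|\cdot\|_{H^1}$, their product is $O(\X_{m-1}\X_m)=O(\X_m)$. Now \eqref{UHm}, \eqref{fHm} and Gronwall's inequality bound $\X_m$.
\end{proof}

The equations express the time derivatives of $(f,\psi,\Pi,b)$ through spatial derivatives and radial integrals. By Proposition \ref{higher}, the solution therefore extends smoothly to $t=T_*$. It induces localized areal data there, and these determine its Taylor series in $t$. Applying local existence at $t=T_*$ proves Theorem \ref{local}.

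\section{Morawetz estimates}\label{sec.mor}

From now on \eqref{crit} is not assumed. We begin with a consequence of Stokes' theorem.

\begin{lemma}\label{stokes}
Suppose that $\rd_r\mathcal P-\rd_t\mathcal J=\mathcal B+\mathcal B'$, where $\mathcal P$ vanishes at $r=0$ and $r=\infty$. Suppose also that $\mathcal B\geq0$ and
$$
\sup_t\int_0^\infty|\mathcal J|\,dr+\iint|\mathcal B'|\,dr\,dt\ls1 .
$$
Then $\iint\mathcal B\,dr\,dt\ls1$, and $|\int_\gamma\mathcal P\,dt+\mathcal J\,dr|\ls1$ for every causal curve $\gamma$.
\end{lemma}

\begin{proof}
Integrate first over $0<r<\infty$, and then over $0<r<\gamma(t)$.
\end{proof}

Along a causal curve with $\dot\gamma=c\nu$, define the flux density
\begin{equation}\label{flux}
\mathcal F=r(|U|^2+2\nu\Pi\Psi)=r(\Pi+\nu\Psi)^2+r(1-\nu^2)\Psi^2\geq(1-|\nu|)\,r|U|^2 .
\end{equation}

\begin{proposition}\label{morawetz}
We have
\begin{equation}\label{bulk}
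\int_0^{T_*}\!\!\int_0^\infty\Big(\frac{q^2}{r^2}+r|c_r||U|^2\Big)dr\,dt\ls1,
\end{equation}
and $\int_\gamma\mathcal F\,dt\ls1$ for every causal curve $\gamma$.
\end{proposition}

\begin{proof}
From \eqref{wave} we obtain
\begin{equation}\label{mom.psi}
(cr|U|^2)_r-(2r\Pi\Psi)_t=c(\Pi^2-\Psi^2)-rc_r|U|^2-2re^{a+b}S\Psi .
\end{equation}
By \eqref{qeq} and \eqref{wave}, $c\Psi^2=(q\Psi)_t-(cq\Pi)_r+c\Pi q_r-\sigma\Psi$. Also
$$
c\Pi(\Pi-q_r)=\frac{c\Pi q}r=\Big(\frac{cq^2}{2r}\Big)_r+\frac{3cq^2}{2r^2}-\frac{c_rq^2}{2r}.
$$
We substitute these in \eqref{mom.psi} and recall that $c_r\leq0$. The result is an identity as in Lemma \ref{stokes}, with
\begin{gather*}
\mathcal P=c\Big(r|U|^2-q\Pi-\frac{q^2}{2r}\Big),\qquad \mathcal J=2r\Pi\Psi-q\Psi,\\
\mathcal B=\frac{3cq^2}{2r^2}+|c_r|\Big(r|U|^2+\frac{q^2}{2r}\Big),\qquad \mathcal B'=\sigma\Psi-2re^{a+b}S\Psi .
\end{gather*}
The hypotheses of the lemma follow from Propositions \ref{cons} and \ref{source}. This proves \eqref{bulk}. On a causal curve,
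$$
\mathcal P+c\nu\mathcal J=c\Big(\mathcal F-q(\Pi+\nu\Psi)-\frac{q^2}{2r}\Big)\geq c\Big(\frac{\mathcal F}2-\frac{q^2}r\Big),
$$
and so
\begin{equation}\label{flux.q}
\int_\gamma\mathcal F\,dt\ls1+\int_\gamma\frac{q^2}r\,dt .
\end{equation}

Fix $T<T_*$. Let $\mathfrak F<\infty$ be the supremum of $\int_\gamma\mathcal F\,dt$ over the causal curves in $0\leq t\leq T$, and let $\gamma$ be such a curve. Because $c$ decreases in $r$, the curve $l\gamma$ is causal with $|\nu|\leq l$ for $0<l<1$. By \eqref{flux},
$$
\big\|(l\gamma)^{1/2}\Pi(t,l\gamma)\big\|_{L^2_t}\leq\mathfrak F^{1/2}(1-l)^{-1/2}.
$$
For $0<\lambda<1$, the definition of $q$ gives
$$
\gamma^{-1/2}|q(t,\gamma)|\leq\gamma^{-1/2}|q(t,\lambda\gamma)|+\int_\lambda^1(l\gamma)^{1/2}|\Pi(t,l\gamma)|\,dl .
$$
Take the $L^2_t$ norm, square, and average over $\lambda\in[1-\delta,1]$. By \eqref{bulk},
$$
\int_\gamma\frac{q^2}r\,dt\leq\frac2\delta\iint\frac{q^2}{r^2}\,dr\,dt+8\delta\,\mathfrak F\ls\delta^{-1}+\delta\,\mathfrak F .
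$$
For a small fixed $\delta$, \eqref{flux.q} now yields $\mathfrak F\ls1$, uniformly in $T$.
\end{proof}

We can now estimate the form \eqref{varpi}.

\begin{proposition}\label{connection}
For every causal curve $\gamma$, we have $|\int_\gamma\varpi|\ls1$.
\end{proposition}

\begin{proof}
Let $\mathcal P=cre^{2b}P_r$ and $\mathcal J=-re^{2b}j$. By \eqref{constr}, $\varpi=c\mathcal F\,dt+\mathcal P\,dt+\mathcal J\,dr$ along $\gamma$. The first term is controlled by Proposition \ref{morawetz}. Subtracting \eqref{mom.psi} from \eqref{gauss} gives
$$
\rd_r\mathcal P-\rd_t\mathcal J=ce^{2b}P_\theta+\big(rc_r|U|^2+2re^{a+b}S\Psi\big).
$$
The first term on the right is non-negative. The bracket is integrable, by \eqref{bulk} and Proposition \ref{source}. Since $|j|\leq\rho$, Lemma \ref{stokes} applies.
\end{proof}

\section{Momentum estimates}\label{sec.mom}

In this section and the next, we fix $T\in(T_*/2,T_*)$ and work on $0\leq t\leq T$. Put
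$$
X=2+\sup_{[0,T]\times\R^2}|U| .
$$
We write $A\la B$ if, for every $\ep>0$, we have $A\leq C_\ep X^\ep B$ with $C_\ep$ independent of $T$. Such inequalities can be multiplied.

For $r\leq1/X$ we have $|\psi(t,r)-\psi(t,1/X)|\leq1$. So Proposition \ref{source} gives the Brezis-Gallouet bound $|\psi|\ls\sqrt{\log X}$ (cf.\ \cite{BG}). In particular, on the support of $f$,
\begin{equation}\label{Mbd}
|\psi|+M+M^{-1}\la1 .
\end{equation}

\begin{proposition}\label{momentum}
On the support of $f$ we have $E\la1$. Consequently $\rho$, $S$ and $\langle E\rangle$ are $\la1$, and $\cosh\chi\la1$.
\end{proposition}

\begin{proof}
Along a particle, set
$$
\tilde\chi=\chi+\int_0^t\varpi,\qquad \tilde E=\mu\cosh\tilde\chi,\qquad \mathfrak a=\frac{L^2}{r^3E^2},\qquad \mathfrak e=\frac{M^2}{E^2}|U| .
$$
Proposition \ref{connection} says that $|\tilde\chi-\chi|\ls1$. Since $E=\mu\cosh\chi$, it follows that
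$$
\tilde E\sim E,\qquad 1-\tanh^2\tilde\chi\sim1-\wh^2=\frac{\mu^2}{E^2},\qquad |\tanh\tilde\chi-\wh|\ls\frac{\mu^2}{E^2}.
$$
By \eqref{rapidity} and $|\rd_\psi\log M|\leq2$,
\begin{gather*}
\dot{\tilde\chi}=-(c\,\rd_r+\wh\,\rd_t)\log\mu=\frac{cL^2}{r^3\mu^2}+O\Big(\frac{M^2}{\mu^2}|U|\Big),\\
\frac d{dt}\log\tilde E=(1-\wh^2)\,\rd_t\log\mu+(\tanh\tilde\chi-\wh)\,\dot{\tilde\chi}.
\end{gather*}
Hence, for some $C_0\ls1$,
\begin{equation}\label{monotone}
\frac d{dt}\tanh\tilde\chi\geq C_0^{-1}\mathfrak a-C_0\mathfrak e,\qquad \frac d{dt}\log\tilde E\leq C_0(\mathfrak a+\mathfrak e).
\end{equation}
The function $\mathcal Y=\log\tilde E-C_0^2\tanh\tilde\chi$ therefore satisfies $e^{\mathcal Y}\sim E$ and $\dot{\mathcal Y}\ls\mathfrak e$.

Let $M_*\la1$ be the larger of $1$ and the supremum of $M$ on the support. Fix a small $\alpha>0$; constants may now depend on $\alpha$. Let $A\geq C_1M_*$, where $C_1$ is large and exceeds all the initial values of $e^{\mathcal Y}$. Suppose that $\mathcal Y$ reaches $1+\log A$. Then there is an interval on which $\mathcal Y\geq\log A$ and over which $\mathcal Y$ increases by $1$. On this interval $E\gtrsim A$ and
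$$
I:=\int\mathfrak e\,dt\gtrsim1 .
$$

We first bound the time spent near the axis. Note that $\wh\tanh\tilde\chi\geq1-C\mu^2/E^2$ and $\mu^2/E^2=M^2/E^2+r\mathfrak a$. With \eqref{monotone}, this gives
$$
\frac d{dt}(r^\alpha\tanh\tilde\chi)\geq\alpha c\,r^{\alpha-1}\Big(1-C\frac{M_*^2}{A^2}\Big)+(C_0^{-1}-C\alpha)r^\alpha\mathfrak a-C_0r^\alpha\mathfrak e,
$$
where $C$ is independent of $\alpha$. For $\alpha$ small and $C_1$ large, we conclude that
$$
\mathcal N:=\int r^{\alpha-1}dt\ls1+I\ls I .
$$

Now we estimate $I$. Where $r\geq1/X$, we use $\mathfrak e\ls M_*A^{-1}(1-\wh^2)^{1/2}|U|$, the Cauchy-Schwarz inequality, \eqref{flux} and Proposition \ref{morawetz}. Where $r<1/X$, we use $|U|\leq X\leq X^\alpha r^{\alpha-1}$. With $\Gamma=M_*X^{\alpha/2}/A$, we get
$$
I\ls\Gamma\mathcal N^{1/2}+\Gamma^2\mathcal N\ls(\Gamma+\Gamma^2)\,I .
$$
Thus $\Gamma\gtrsim1$, that is, $A\ls M_*X^{\alpha/2}$. Since $\alpha$ is arbitrarily small, $E\la1$. The other bounds follow from \eqref{Mbd} and the boundedness of $f$ and $k$.
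\end{proof}

\section{Glassey-Strauss decomposition of the wave field}\label{sec.GS}

\subsection{Null coordinates}
Define $\ub$ to be constant on ingoing rays, with $\ub=t$ on the axis and $\ub=T+r$ on $\{t=T\}$. Define $u$ to be constant on outgoing rays, with $u=t$ on the axis and $u=-r$ on $\{t=0\}$. Follow an ingoing ray forwards, or an outgoing ray backwards, until it meets the curve on which its label is prescribed. We call that point its \emph{end}. On the way the radius decreases, and the elapsed time is at most a constant times the starting radius.

Since $c=1+O(r^2)$ on $[0,T]$ (with a constant depending on $T$), the functions $u$ and $\ub$ are $C^2$. They are smooth off the two rays $u=0$ and $\ub=T$. Put
$$
\tau=\frac{\ub+u}2,\qquad s=\frac{\ub-u}2,\qquad y=(s\cos\theta,s\sin\theta),\qquad \omega=\sqrt{r/s}.
$$
In this section $\rd$ denotes any first derivative in $(\tau,y)$, and all estimates concern the region $r\leq R_0+T_*$. We have
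\begin{equation}\label{nullmetric}
g=e^{2\eta}(-d\tau^2+ds^2)+r^2d\theta^2,\qquad e^{2\eta}=-4e^{2b}r_ur_{\ub},
\end{equation}
where $r_{\ub}=1/(2\ub_r)$ and $r_u=1/(2u_r)$.

\begin{lemma}\label{coords}
We have $r_{\ub}\sim-r_u\sim e^\eta\sim\omega\sim1$, and
\begin{gather}
|r_{\ub}-\tfrac12|+|r_u+\tfrac12|+|\omega-1|\la s^2,\qquad |\rd\omega|\la s,\label{rfirst}\\
r_{u\ub}=\tfrac14e^{2\eta}r\langle\mu^2\rangle,\qquad \eta_{u\ub}=-\tfrac14e^{2\eta}\big(P_\theta+e^{-2b}(\Pi^2-\Psi^2)\big).\label{rsecond}
\end{gather}
\end{lemma}

\begin{proof}
Differentiating $\ub_t=c\,\ub_r$ and $u_t=-c\,u_r$ gives
$$
(\rd_t-c\,\rd_r)\log\ub_r=c_r,\qquad (\rd_t+c\,\rd_r)\log|u_r|=-c_r .
$$
At the end of the ray, $\ub_r=1$ or $u_r=-1$ respectively. The integral of $|c_r|$ up to the end is $\ls1$ by \eqref{rayflux}. It is also $\la r^2$, since $|c_r|\la r$ by Proposition \ref{momentum}. Hence $\rd_rs\sim1$ and $|\rd_rs-1|\la r^2$. Integration from the axis gives $s\sim r$ and $|s-r|\la r^3$, and \eqref{rfirst} follows. The first equation in \eqref{rsecond} is the transport equation for $\ub_r$, rewritten with \eqref{energy} and \eqref{nullmetric}. The second is \eqref{gauss} in the new coordinates.
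\end{proof}

Choose a smooth function $\zeta(t)$ which vanishes for $t\leq T_*/4$ and equals $1$ for $t\geq T_*/2$. Then $\Box_g(\zeta\psi)=-\zeta S-\mathcal E$, where $\mathcal E$ is smooth, compactly supported and independent of $T$. Let $\Phi=\omega\zeta\psi$, extended by zero to the past. By \eqref{nullmetric} and \eqref{rsecond},
\begin{equation}\label{flat}
(\rd_\tau^2-\Delta_y)\Phi=F_1+F_2,
\end{equation}
where
\begin{gather*}
F_1=\zeta\omega e^{2\eta}\big(S+\tfrac12\psi\langle\mu^2\rangle\big),\\
F_2=V\Phi+\omega e^{2\eta}\mathcal E,\qquad V=-\frac{r_ur_{\ub}}{r^2}-\frac1{4s^2}.
\end{gather*}
The function $\Phi$ is Lipschitz, so \eqref{flat} holds across $y=0$ in the sense of distributions. By \eqref{rfirst} and Proposition \ref{momentum}, $|V|+|F_1|+|F_2|\la1$. The flat past cone of any point with $t\leq T$ lies in the domain of $\Phi$. Hence $\Phi=\K*(F_1+F_2)$, where
$$
\K(\tau,y)=\frac1{2\pi}\,\frac{\mathbf 1_{\tau>|y|}}{\sqrt{\tau^2-|y|^2}}.
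$$

\subsection{A first estimate for the field}
For $i=0,1$, let $\mathcal A_i$ be the set of $C^1$ functions $\beta$ on $\{\tau>|y|\}$ with $|\beta|\leq\tau^{-i}$ and $|\rd\beta|\leq\tau^{-i-1}$.

\begin{lemma}\label{kernel}
Let $0<\delta<\frac12$ and $\K_i=\mathbf 1_{\tau>|y|}\,\tau^{-i-\frac12}(\tau-|y|)^{-\frac12-\delta}$. Then $\int\K_i\,d\tau\ls_\delta|y|^{-i-\delta}$. For all $\beta\in\mathcal A_i$ and $Z_1,Z_2\in\R^{1+2}$,
$$
|(\beta\K)(Z_1)-(\beta\K)(Z_2)|\ls|Z_1-Z_2|^\delta\big(\K_i(Z_1)+\K_i(Z_2)\big).
$$
\end{lemma}

\begin{proof}
The first claim follows by scaling. Let $d=\tau-|y|$. Where $d>0$, we have $|\beta\K|\ls\tau^{-i-\frac12}d^{-\frac12}$ and $|\rd(\beta\K)|\ls\tau^{-i-\frac12}d^{-\frac32}$. If $d\geq4|Z_1-Z_2|$ at one of the two points, we use the mean value theorem. Otherwise we use the triangle inequality.
\end{proof}

In particular, if $F$ is supported in a fixed bounded set and $|F|\leq|y|^{-1}$, then
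\begin{equation}\label{holder}
\|\K*F\|_{C^\delta}\ls_\delta1,\qquad 0<\delta<\tfrac12 .
\end{equation}
Here the $C^\delta$ seminorm controls the supremum, since $\K*F$ vanishes at early times.

\begin{proposition}\label{first}
We have $|U|\la r^{-1/2}$.
\end{proposition}

\begin{proof}
Let $\ep>0$ be small. By \eqref{holder}, $\|\Phi\|_{C^{1/2-\ep}}\la1$. Also $|\rd\Phi|\la X$. By interpolation, the $C^{1/2+\ep}$ norm of $\Phi$ along any ray is $\la X^{4\ep}$. With $F=F_1+F_2$, equation \eqref{flat} reads
$$
4\,\rd_u(s^{\frac12}\Phi_{\ub})=-s^{-\frac12}\Phi_u+s^{\frac12}F,\qquad 4\,\rd_{\ub}(s^{\frac12}\Phi_u)=s^{-\frac12}\Phi_{\ub}+s^{\frac12}F .
$$
We integrate these backwards along rays. Each ray reaches $t=0$ or the axis, and there the differentiated quantity vanishes. Let $\Phi_*$ be the value of $\Phi$ at the point of the segment closest to the axis. Then $|\Phi-\Phi_*|\la X^{4\ep}s^{1/2+\ep}$, and so
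$$
\Big|\int s^{-\frac12}d\Phi\Big|=\Big|\big[s^{-\frac12}(\Phi-\Phi_*)\big]+\frac12\int s^{-\frac32}(\Phi-\Phi_*)\,ds\Big|\la X^{4\ep}.
$$
As $\ep$ is arbitrary, $|\rd\Phi|\la s^{-1/2}$. This gives the claim for $t\geq T_*/2$, where $\psi=\Phi/\omega$. For earlier times it is trivial.
\end{proof}

\subsection{Estimates for the geometry and the particles}
In the rest of this section, particles are parametrized by $\tau$ and a dot denotes $\frac d{d\tau}$. Write $\dot s=\tanh\xi$. Since $e^{2\xi}=e^{2\chi}\,\ub_r/|u_r|$, we have $\cosh\xi\la1$, that is,
\begin{equation}\label{timelike}
(1-|\dot s|)^{-1}\la1 .
\end{equation}
For a function $h$ on phase space, let $[h]$ be the density, with respect to $d\tau\,ds$, of the image of the measure $h\,d\tau\,d\m$ under the particle trajectories. The measure $\langle h\rangle\,d\mathrm{vol}_g$ is the image of $h\,e^aE^{-1}dt\,d\m$. Also $e^adt/\cosh\chi=e^\eta d\tau/\cosh\xi$. Therefore
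\begin{equation}\label{lagr}
2\pi e^{2\eta}r\langle h\rangle=\Big[\frac{e^\eta h}{\mu\cosh\xi}\Big],\qquad\mbox{and in particular}\quad [1]\la s .
\end{equation}
We call $h$ \emph{admissible} if $|h|\la1$ and $|\dot h|\la s^{-1}$ along all particles.

\begin{lemma}\label{geometry}
We have $|\rd\eta|\la1$ and $|\ddot s|\la s^{-1}$. There are admissible functions $h_0,h_1$ with $r_{u\ub}=[h_0]$ and $sF_1=[h_1]$. Finally, $|\rd F_2|\la s^{-1}$.
\end{lemma}

\begin{proof}
The function $r_{\ub}$ is constant on the axis and on $\{t=T\}$. Differentiating along these curves shows that
\begin{equation}\label{end}
|r_{\ub\ub}|\ls|r_{u\ub}|\la r\quad\mbox{at the end of an ingoing ray}.
\end{equation}
By \eqref{constr} and Proposition \ref{first}, $|\rd b|\la1$. So \eqref{nullmetric} gives $|\eta_{\ub}|\la1$ at the end. By \eqref{rsecond}, $|\eta_{u\ub}|\la\min\{X^2,r^{-1}\}$, and the integral of this along a ray is $\la1+\log X\la1$. Hence $|\eta_{\ub}|\la1$ everywhere. The same argument on outgoing rays bounds $\eta_u$.

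In the coordinates \eqref{nullmetric}, equation \eqref{rapidity} becomes $\dot\xi=-(\rd_s+\dot s\,\rd_\tau)(\eta+\log\mu)$. Since $|\rd\log\mu|\ls|U|+r^{-1}\la s^{-1}$, we get $|\dot\xi|+|\ddot s|\la s^{-1}$. The existence of $h_0$ and $h_1$ now follows from \eqref{lagr}, \eqref{rsecond} and the definition of $F_1$.

Differentiating a test function along the particles gives the distributional identity $\rd_u[h\dot u]+\rd_{\ub}[h\dot\ub]=[\dot h]$ for $s>0$. By \eqref{timelike}, the function $h=h_0/\dot\ub=h_0/(1+\dot s)$ is admissible. With this choice,
$$
\rd_u\big(r_{\ub\ub}+[h\dot u]\big)=[\dot h],\qquad |[h\dot u]|\la s,\qquad |[\dot h]|\la1 .
$$
The differentiated quantity is continuous, so we may integrate along each ingoing ray up to its end. With \eqref{end}, this gives $|r_{\ub\ub}|\la s$. In the same way $|r_{uu}|\la s$. Now
$$
\rd V=-\frac{\rd(r_ur_{\ub})}{r^2}+\Big(\frac{2r_ur_{\ub}\,\rd r}{r^3}+\frac{\rd s}{2s^3}\Big).
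$$
The first term is $\la s^{-1}$. So is the bracket, since its leading parts cancel by \eqref{rfirst}. With Proposition \ref{first}, we conclude that $|\rd F_2|\la s^{-1}$.
\end{proof}

\subsection{Decomposition of the first derivatives}

\begin{proposition}\label{GSprop}
We have $\|\rd\Phi\|_{C^{1/3}}\la1$.
\end{proposition}

\begin{proof}
The term $\rd(\K*F_2)=\K*\rd F_2$ is controlled by Lemma \ref{geometry} and \eqref{holder}.

To treat $F_1$, approximate $\K$ by $\K^\ep=\mathbf 1_{\tau>0}\,\kappa_\ep(\tau^2-|y|^2)$. Here $\kappa_\ep$ is smooth, vanishes on $(-\infty,\ep]$, and $0\leq\K^\ep\uparrow\K$. For $\upsilon\in\R^2$ with $|\upsilon|<1$, let $\mathcal T=\rd_\tau+\upsilon\cdot\nabla_y$. A direct computation gives
\begin{equation}\label{division}
(\rd_\tau,\nabla_y)\K^\ep=\beta\,\mathcal T\K^\ep,\qquad \beta(\tau,y;\upsilon)=\frac{(\tau,-y)}{\tau-\upsilon\cdot y}.
\end{equation}
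The components of $\beta$ and $\nabla_\upsilon\beta$ lie in $\mathcal A_0$, and those of $\mathcal T\beta$ lie in $\mathcal A_1$, up to factors which are polynomial in $(1-|\upsilon|)^{-1}$.

To each particle and each unit vector $e_\vartheta$, we associate the radial world line $Z'(\tau')=(\tau',s(\tau')e_\vartheta)$. Its velocity is $\upsilon=\dot s\,e_\vartheta$. Since $sF_1=[h_1]$,
$$
(\K^\ep*F_1)(Z)=\iiint h_1\,\K^\ep(Z-Z')\,d\tau'\,d\vartheta\,d\m .
$$
Differentiate in $Z$ and apply \eqref{division}. Then use $(\mathcal T\K^\ep)(Z-Z')=-\frac d{d\tau'}\K^\ep(Z-Z')$ to integrate by parts in $\tau'$. There are no boundary terms, because $h_1$ vanishes near $t=0$ and $\K^\ep$ is supported inside the cone. As $\ep\to0$, dominated convergence gives
\begin{equation}\label{GSformula}
(\rd_\tau,\nabla_y)(\K*F_1)(Z)=\iiint\Big(\big(\dot h_1\beta+h_1\dot\upsilon\cdot\nabla_\upsilon\beta-h_1\mathcal T\beta\big)\K\Big)(Z-Z')\,d\tau'\,d\vartheta\,d\m .
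\end{equation}

By \eqref{lagr}, the image of $d\tau'\,d\vartheta\,d\m$ has density $\la1$ with respect to $d\tau'\,dy'$, and it has bounded support. By Lemma \ref{geometry}, $|\dot h_1|+|h_1\dot\upsilon|\la|y'|^{-1}$. We apply Lemma \ref{kernel} with $\delta=\frac13$, together with \eqref{timelike}. It follows that the $C^{1/3}$ seminorm of \eqref{GSformula} is
$$
\la\sup_y\int_{|y'|\ls1}\Big(\frac1{|y-y'|^{1/3}|y'|}+\frac1{|y-y'|^{4/3}}\Big)dy'\ls1 .
$$
The supremum is bounded as well, since \eqref{GSformula} vanishes at early times.
\end{proof}

\section{Proof of global existence (Theorem \ref{main})}\label{sec.proof}

\subsection{Localized data}
Suppose that the maximal interval of existence is $[0,T_*)$ with $T_*<\infty$, and let $T\in(T_*/2,T_*)$. We have $\Pi=\ub_r\psi_{\ub}-u_r\psi_u$ and $\Psi=\ub_r\psi_{\ub}+u_r\psi_u$. For $t\geq T_*/2$ we also have $\psi=\Phi/\omega$. So Lemma \ref{coords} and Proposition \ref{GSprop} give $X\la1$. In particular $X\leq CX^{1/2}$ with $C$ independent of $T$, and therefore
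$$
X\ls1 .
$$
Every estimate written with $\la$ now holds with $\ls$, uniformly in $T$. By Proposition \ref{momentum}, the first two conditions in \eqref{crit} are satisfied.

For the third condition, \eqref{rfirst} shows that $\Pi=\Phi_\tau+O(r)$ and $\Psi=\Phi_s+O(r)$ for $t\geq T_*/2$. The points $(t,r)$ and $(t,0)$ are at distance $O(r)$ in the coordinates $(\tau,y)$. Moreover $\nabla_y\Phi$ vanishes on the axis, being the continuous gradient of a radial function. Proposition \ref{GSprop} thus yields the last bound in \eqref{crit} for $t\geq T_*/2$. For earlier times it holds by smoothness.

By Theorem \ref{local} the solution extends beyond $T_*$, which is a contradiction. Negative times follow by time reversal. The bounds on $a$ and $b$ are in Proposition \ref{cons}.

\subsection{General data}
Let $R>0$. Multiply $f_0(r,w,L,k)$ by a cutoff which equals $1$ for $r\leq R$ and $0$ for $r\geq R+1$. Multiply $\Pi_0$ and $\rd_r\psi_0$ by a cutoff which equals $1$ for $r\leq R+1$ and $0$ for $r\geq R+2$. This does not increase $\rho$ or $|U|$ at any point. By comparison, the first equation in \eqref{constr} has a global solution for the new data.

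The new $\psi_0$ is constant for large $r$. That constant can be set to zero, without changing $\bg$, by rescaling $t$ and $r$ by a common factor and $z$ by its inverse. So the new data have a global solution. Since $c\leq1$, geometric uniqueness shows that the solutions obtained for radii larger than $R$ agree in $\{r+|t|<R\}$. Letting $R\to\infty$ gives a smooth solution on $\mathcal M=\R^{1+3}$ with locally bounded momentum support.

\subsection{Conclusion of the proof}
It remains to show that $\mathcal M$ is maximal. Along causal curves of $\bg$ we have $|\dot r|\leq1$, and $\dot x$ and $\dot z$ are bounded over compact sets of $(t,x)$. So $\Sigma=\{t=0\}$ is a Cauchy surface, and $\mathcal M$ embeds into the maximal development.

Suppose that the embedding is not onto. Then some timelike curve from $\Sigma$, say future directed, leaves $\mathcal M$ for the first time at a point $\mathsf p$. Along this curve $t\to\infty$. By global hyperbolicity, $J^-(\mathsf p)\cap\Sigma$ is compact, and hence contained in some set $\{r\leq R\}$.

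From a point of the curve at time $t$, follow the ingoing ray backwards. It meets $\Sigma$ at a radius at most $R$. By \eqref{bray}, $b\leq b_0(R)$ on this ray, so $c\geq e^{-b_0(R)}$ there. It follows that $t\leq Re^{b_0(R)}$, which is a contradiction. This proves Theorem \ref{main}. \qed

\end{document}
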